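\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Positivity theorem for varieties of general type with large linear fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

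\textbf{Abstract.} Koll\'ar expected that a projective variety of general type with enough fundamental group has $\chi(X,K_X)>0$. Ein and Lazarsfeld showed that a generically large fundamental group is not enough. We prove the inequality when the fundamental group has a large linear representation, over a field of any characteristic, and we allow canonical Gorenstein singularities. The main step is an extension theorem for square integrable canonical forms from the fibres of a Shafarevich fibration. As a byproduct, we obtain the same inequality for generically large representations with semisimple Zariski closure. As an application, we show that the geometric genus grows linearly in towers of \'etale covers.

\tableofcontents

\section{Introduction}
Let $X$ be a normal complex projective variety of dimension $n$. A homomorphism $\rho$ from $\pi_1(X)$ to a group is called \emph{large} if, for every subvariety $Z\subset X$ of positive dimension, the fundamental group of the normalization of $Z$ has infinite image under $\rho$. It is called \emph{generically large} if this holds for the subvarieties through a very general point. The identity of $\pi_1(X)$ is large when the universal cover is Stein or contractible, and when $X$ is finite over an abelian variety.

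Koll\'ar \cite[17.9 and 18.12.1]{Ko} conjectured that such conditions control the sign of the holomorphic Euler characteristic. One should have $\chi(X,K_X)\geq0$, and the inequality should be strict for varieties of general type. The weak inequality was known for varieties of maximal Albanese dimension by the work of Green and Lazarsfeld \cite{GL1}. Deng and Wang extended it to complex linear groups.

\begin{thm}[{\cite[Theorem A]{DW}}]\label{tha}
Let $X$ be a smooth projective variety with a generically large representation $\pi_1(X)\to{\rm GL}_d(\C)$. Then $\chi(X,K_X)\geq0$. If $\chi(X,K_X)>0$, then $X$ is of general type.
\end{thm}

The strict inequality is false in this generality. Ein and Lazarsfeld \cite{EL} considered the quotient $X_0$ of a product of three bielliptic curves by the diagonal involution. It is finite over an abelian threefold and has terminal singularities of index two. Its resolution is of general type and has $\chi=0$. This resolution contains rational curves, so the example leaves open the case of smooth varieties with large fundamental group, and in particular of aspherical ones.

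We settle this case for linear representations. The main result is the following.

\begin{thm}\label{thb}
Let $X$ be a complex projective variety of general type which is smooth, or more generally has canonical Gorenstein singularities. Suppose that $\pi_1(X)$ has a large linear representation over some field. Then $\chi(X,K_X)>0$.
\end{thm}

The variety $X_0$ shows that the Gorenstein condition cannot be dropped, and its resolution shows that ``large'' cannot be replaced by ``generically large''. We do not treat large fundamental groups which have no large linear representation.

The difficulty is that one has to construct an $L^2$ holomorphic $n$-form on the universal cover, and the usual tool for this, a bounded strictly plurisubharmonic function, is not at hand. A representation over a non-archimedean local field provides only a plurisubharmonic function $\psi$ of linear growth, and so only forms that are integrable against $e^{-T\psi}$ with $T$ large. Our strategy is to lower $T$ to zero. We prove that, for a representation with simple Zariski closure, the $L^2$ holomorphic $n$-forms are dense in each of these weighted spaces (Theorem~\ref{density}). This yields an extension theorem from the fibres of a Shafarevich fibration (Theorem~\ref{ext}) and reduces Theorem~\ref{thb} to varieties that are finite over an abelian variety. For those we show that $\chi=0$ would produce a holomorphic $1$-form without zeros, which is impossible by a theorem of Popa and Schnell \cite{PS}.

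As a byproduct, $\chi(X,K_X)>0$ holds for every smooth $X$ with a generically large representation whose Zariski closure is semisimple (Theorem~\ref{semisimple}).

Let us compare this with earlier work. For smooth $X$ of dimension at most three, Theorem~\ref{thb} follows from the Miyaoka--Yau inequality \cite{Mi}. In higher dimension, strict positivity was proved by Gromov \cite{Gr} for K\"ahler hyperbolic manifolds. His method was extended to variations of Hodge structure by Eyssidieux \cite{Ey1} and to weakly K\"ahler hyperbolic manifolds in \cite{BDET}. These results need a class with a bounded primitive on the universal cover, and they do not apply, for instance, when $\pi_1(X)$ is abelian. Varieties of maximal Albanese dimension with $\chi=0$ were studied in \cite{CDJ}, and we use the decomposition theorem of Chen and Jiang \cite{CJ}. Our vanishing arguments follow Gromov, Jost--Zuo \cite{JZ} and Deng--Wang. We include them because we need the vanishing on coverings of fibres, and for representations in positive characteristic.

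The paper is organized as follows. Section~\ref{sec:2} collects the plurisubharmonic functions attached to linear representations. Section~\ref{sec:3} proves the density theorem. Section~\ref{sec:4} contains the extension and vanishing theorems. Theorem~\ref{thb} is proved in Section~\ref{sec:5}, and Section~\ref{sec:6} gives the application to \'etale covers.

\section{Coverings and plurisubharmonic functions}\label{sec:2}
\subsection{Square integrable holomorphic forms}
Until Section~\ref{sec:5}, $X$ is a connected smooth projective variety of dimension $n$ with a K\"ahler form $\omega$. Coverings are connected and carry the pulled back metric. We write $H^p_{(2)}(\wt X)$ for the space of $L^2$ holomorphic $p$-forms on a covering $\wt X$. Such forms are closed. If the covering is Galois with group $\Gamma$, Atiyah's index theorem \cite{At} and Hodge symmetry give
\begin{equation}\label{atiyah}
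\chi(X,K_X)=\sum_{p=0}^n(-1)^{n-p}\dim_\Gamma H^p_{(2)}(\wt X).
\end{equation}

A \emph{fibration} of $X$ is a dominant rational map $f:X\dashrightarrow Y$ with irreducible general fibre $F$. We tacitly blow up so that $f$ is a morphism of smooth varieties. This changes neither $\pi_1(X)$ nor $\chi(X,K_X)$, and $L^2$ holomorphic forms pull back to $L^2$ holomorphic forms. The image of $\pi_1(F)$ in $\pi_1(X)$ is a normal subgroup. Given a Galois covering $\wt X$, we denote by $\wt F$ a component of the preimage of $F$. We abbreviate plurisubharmonic to psh.

\begin{defn}
A continuous psh function $\psi$ on a Galois covering $\wt X$ is \emph{adapted} to $f$ if there are a coordinate ball $B\subset Y$ over which $f$ is smooth, and a component $U\subset\wt X$ of the preimage of $B$, such that $\psi|_U$ is the pull-back of a strictly psh function on $B$.
\end{defn}

The next lemma is Gromov's argument, in the relative form of \cite[Section 2]{DW}.

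\begin{lem}\label{gromov}
Let $\psi$ be a Lipschitz psh function on a covering $\wt X$, and let $s\in H^p_{(2)}(\wt X)$ with $p<n$.

(i). We have $\ddb\psi\wedge s\wedge\bar s\wedge\omega^{n-p-1}=0$.

(ii). Suppose that $\wt X$ is Galois, that $\psi$ is adapted to $f$, and that $H^q_{(2)}(\wt F)=0$ for $q<\dim F$ and almost every fibre $F$. Then $s=0$.
\end{lem}
\begin{proof}
Up to a constant factor the expression in (i) is a positive measure, and it is the differential of an $L^1$ form. Cut-off functions with gradient tending to zero show that its mass is zero.

For (ii), let $y_1,\dots,y_m$ be the coordinates of $B$. By (i), $dy_j\wedge s=0$ on $U$ for all $j$. Hence $s=dy_1\wedge\dots\wedge dy_m\wedge s'$, where $s'$ is a relative holomorphic form of degree $p-m<\dim F$. By Fubini's theorem $s'$ is $L^2$ on almost every $\wt F$, so it vanishes.
\end{proof}

For a function $\psi$ on a covering, let $\cH_t=\cH_t(\psi)$ be the Hilbert space of holomorphic $n$-forms $s$ with $\int|s|^2e^{-t\psi}<\infty$. The norm does not depend on $\omega$.

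\begin{lem}\label{OT}
Let $\psi$ be adapted to $f$. If $\wt F$ carries a non-zero $L^2$ holomorphic form of top degree for almost every $F$, then $\cH_T(\psi)\neq0$ for $T$ large.
\end{lem}
\begin{proof}
Shrink $B$ to a ball $\{|y|<1\}$ such that the central fibre $\wt F\subset U$ carries such a form $\tau$. Remove from $X$ an ample divisor not containing $F$. Then $\wt X$ and $U$ become Stein, and locally $L^2$ holomorphic $n$-forms extend across the removed divisor. By the Ohsawa--Takegoshi theorem \cite{Oh} there is an $L^2$ holomorphic $n$-form $s_0$ on $U$ which equals $\tau\wedge dy_1\wedge\dots\wedge dy_m$ along $\wt F$.

Let $\zeta$ be a cut-off function on $B$ equal to $1$ near $0$, regarded as a function on $\wt X$ supported in $U$. For $T$ large, $\Psi=T\psi+m\zeta\log|y|^2$ is psh, and $\ddb\Psi\geq\ddb|y|^2$ on the support of $\zeta$. The H\"ormander--Demailly estimate \cite{Dm} gives $s_1$ with $\db s_1=\db\zeta\wedge s_0$ and $\int|s_1|^2e^{-\Psi}<\infty$. The form $s_1$ is holomorphic near $\wt F$ and vanishes on it. So $\zeta s_0-s_1$ is a non-zero element of $\cH_T$.
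\end{proof}

\subsection{Two types of representations}
A representation $\sigma$ of $\pi_1(X)$ has a \emph{Shafarevich fibration} $\sh_\sigma:X\dashrightarrow Y$; see \cite{Ca} and \cite[Chapters 3 and 4]{Ko}. It exists also for normal $X$, and it is a proper morphism over a dense open subset of $Y$. A subvariety through a very general point is contracted exactly when the fundamental group of its normalization has finite image under $\sigma$. We put $\sdim\sigma=\dim Y$. This number does not change under generically finite covers of $X$.

\begin{defn}
A representation $\sigma$ is \emph{of type I} if it is an unbounded, absolutely irreducible representation into $\SL_d(\K)$, where $\K$ is a non-archimedean local field, and its Zariski closure in $\SL_d(\overline\K)$ is connected and has no non-trivial proper closed normal subgroup. It is \emph{of type II} if it underlies a polarized complex variation of Hodge structure and has infinite discrete image.
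\end{defn}

Both types are preserved by restriction to subgroups of finite index.

\begin{lem}\label{normal}
The restriction of a representation $\sigma$ of type I to a normal subgroup $N$ is trivial or of type I.
\end{lem}
\begin{proof}
If $\sigma(N)\neq1$, it has the same Zariski closure as the image of $\sigma$. If it were bounded, its span over the valuation ring $\mathcal O$ would be a lattice in $\End(\K^d)$ stable under conjugation by the image of $\sigma$. Then $\sigma$ would be bounded.
\end{proof}

The following is a form of Simpson's dichotomy.

\begin{lem}\label{supply}
Let $N\subset\pi_1(X)$ be a normal subgroup, and let $\rho$ be a linear representation of $\pi_1(X)$ such that $\rho(N)$ is not virtually solvable. After replacing $\pi_1(X)$ by a subgroup of finite index and $N$ by its intersection with that subgroup, there is a representation $\sigma$ of type I or II with $\sigma(N)$ infinite.
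\end{lem}
\begin{proof}
We may assume that the Zariski closure of $\rho$ is connected. It has a simple adjoint quotient in which $N$ is dense. A non-trivial irreducible representation of this quotient gives $\sigma_0:\pi_1(X)\to\SL_d$, with $d\geq2$, which has the following property:

$(*)$ every subgroup of finite index in $N$ acts absolutely irreducibly.

Suppose that some $\sigma_1$ with property $(*)$ has a trace $t$ which is not integral over the prime ring. It is defined over a finitely generated field. This field embeds in a non-archimedean local field with $|t|>1$: fix a suitable image of $t$, and extend using a transcendence basis. Then $\sigma_1$ is unbounded. On a subgroup of finite index its Zariski closure is connected and semisimple. The group $N$ is dense in it, because by Schur's lemma no simple factor can commute with $N$. After a finite extension of the field, the projection to some simple adjoint factor is unbounded. A non-trivial irreducible representation of that factor gives $\sigma$ of type I.

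In positive characteristic this applies to $\sigma_0$. Otherwise its traces would lie in a finite field, and its image would be finite by Burnside's argument.

In characteristic zero, the generic point of each irreducible component of ${\rm Hom}(\pi_1(X),\SL_d)_{\overline\Q}$ through $\sigma_0$ has property $(*)$. So we may assume that all traces of these generic points are algebraic integers. Then the traces are constant on these components, and $\sigma_0$ is rigid. By \cite{Ba} it is conjugate to a representation over the integers of a number field. Its Galois conjugates are rigid too, so they underlie polarized complex variations of Hodge structure \cite[Lemma 4.5]{Si}. Their direct sum is of type II.
\end{proof}

\subsection{Variations of Hodge structure}
The next lemma expresses the hyperbolicity of period maps; compare \cite{Ey1}.

\begin{lem}\label{vhs}
Let $\sigma$ be of type II, and let $\wt X$ be a Galois covering on which $\sigma$ is trivial. Then $\wt X$ carries a Lipschitz psh function and a negative psh function, both adapted to $\sh_\sigma$.
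\end{lem}
\begin{proof}
Regard a flat frame on $\wt X$ as a flat section $E$ of the sum of $d$ copies of the variation, and put $\ell=\log|E|^2$ for the Hodge metric. Let $\theta$ be the Higgs field, let $v$ be a tangent vector, and write $A=\theta(v)$. Flatness gives
$$\partial_v|E|^2=-2\langle AE,E\rangle,\qquad \partial_v\partial_{\bar v}|E|^2=2\big(|AE|^2+|A^*E|^2\big).$$
So $\ell$ is Lipschitz. Let $E_p$ be the Hodge components of $E$. The number $|\langle AE_p,E_{p-1}\rangle|$ is at most the geometric mean of $|AE_p||E_{p-1}|$ and $|E_p||A^*E_{p-1}|$. Therefore
$$|\langle AE,E\rangle|^2\leq\sum_p|AE_p||A^*E_{p-1}|\cdot\sum_p|E_p||E_{p-1}|\leq\frac c2\big(|AE|^2+|A^*E|^2\big)|E|^2,$$
where $c<1$ depends only on the number of Hodge components. With $a=(|AE|^2+|A^*E|^2)/|E|^2$ we get $|\partial_v\ell|^2\leq2ca$ and $\partial_v\partial_{\bar v}\ell\geq2(1-c)a$. Hence $\ell$ and $-e^{-(1-c)\ell/2}$ are psh, and their Levi forms are positive on $v$ when $\theta(v)\neq0$.

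Since the monodromy is discrete, the general fibres of $\sh_\sigma$ are the components of the general fibres of the period map. Thus they are tangent to $\ker\theta$, with equality of tangent spaces at a general point. Both functions are therefore adapted.
\end{proof}

\subsection{Pluriharmonic maps to buildings}\label{sec:2.4}
Let $\sigma:\pi_1(X)\to\SL_d(\K)$ be of type I and put $V=\K^d$. The building $\cB$ of $\SL_d(\K)$ is the set of norms on $V$ of the form
$$\Big\|\sum c_j\varepsilon_j\Big\|=\max_j|c_j|e^{h_j},\qquad \sum h_j=0,$$
where $(\varepsilon_j)$ is a basis of determinant one. Every ultrametric norm is proportional to exactly one of these. For a fixed basis they form an apartment, with Euclidean coordinates $h=(h_j)$. The space $\cB$ is CAT(0), and any two of its points lie in an apartment. Let $o\in\cB$ be the standard norm, whose stabilizer is $\SL_d(\mathcal O)$.

By a \emph{pluriharmonic map} we mean an equivariant Lipschitz map $u$ from the universal cover of $X$ to $\cB$ with the following property. Outside the preimage of a closed set $\Sigma\subset X$ of Hausdorff codimension at least two, $u$ takes values locally in an apartment and its coordinates $h_j$ are pluriharmonic. An irreducible $\sigma$ fixes no point at infinity, so such a map exists by the theorems of Gromov and Schoen \cite{GS}; see also \cite{KS}, \cite{Ey2} and \cite{BDDM}. The definition is stable under pull-back by dominant morphisms. By Eilenberg's slicing inequality it is also stable under restriction to almost every member of a covering family of subvarieties.

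The holomorphic forms $\alpha_j=\partial h_j$ are well defined up to order. Their symmetric functions are bounded, so they extend across $\Sigma$. Consequently, on a generically finite cover of $X$, the \emph{spectral cover}, they become global holomorphic $1$-forms \cite{Zu,Ey2}. We put
$$\eta=\sum_j i\alpha_j\wedge\bar\alpha_j,$$
and we denote the generic rank of $\eta$ by $\rk u$. It is positive because $\sigma$ is unbounded.

A closed set of Hausdorff codimension at least two admits cut-off functions whose gradients tend to zero in $L^1$. Hence a Lipschitz function which is psh outside such a set is psh. In particular, continuous convex functions on $\cB$ pull back to psh functions. We use two kinds of them.

The first is
\begin{equation}\label{psi}
\psi=\big(1+d(u,o)^2\big)^{1/2}.
\end{equation}
On $\cB$ this function is $1$-Lipschitz, and its second derivative along geodesics is at least $\psi^{-3}$. Thus $i\partial\psi\wedge\db\psi\leq\eta$ almost everywhere, and outside $\Sigma$ the current $\ddb\psi$ locally dominates a positive multiple of $\eta$.

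For the second, let $(e_i)$ be the standard basis and put, for $0\neq M\in\End(V)$,
$$b_M(x)=\log\max_i\|Me_i\|_{u(x)}.$$
Outside $\Sigma$ this is locally a maximum of functions $h_j+{\rm const}$. So $b_M$ is psh and
\begin{equation}\label{slopes}
\partial b_M\in\{\alpha_1,\dots,\alpha_d\}\ \text{ a.e.},\qquad b_{\sigma(\gamma)M}(\gamma x)=b_M(x).
\end{equation}
Since $\mathbb P(\End V)$ is compact, the family $(b_M)$ is compact modulo constants for locally uniform convergence. The functions $\psi$ and $b_{\rm id}$ are invariant under $\Gamma_0=\sigma^{-1}(\SL_d(\mathcal O))$.

\section{Canonical forms with weights}\label{sec:3}
We keep the notation of Section~\ref{sec:2.4}. In this section $\wt X$ is the universal cover, and $\wh X$ is its quotient by any subgroup of $\Gamma_0$. The spaces $\cH_t$ are formed on $\wh X$ with the function \eqref{psi}. Our main result here is the following.

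\begin{thm}\label{density}
For every $T\geq0$, the space $\cH_0$ is dense in $\cH_T$.
\end{thm}

Under a generically finite cover of $X$, pull-back and trace of $n$-forms are bounded on each $\cH_t$, and their composition is multiplication by the degree. We may therefore pass to the spectral cover. So we assume in this section that the $\alpha_j$ are global holomorphic forms on $X$, and that $\eta\leq\omega$.

For a form $\varphi$ of type $(n-1,0)$, let $[\varphi]=i^{(n-1)^2}\varphi\wedge\bar\varphi$ and
$$w(\varphi)=(\alpha_1\wedge\varphi,\dots,\alpha_d\wedge\varphi),\qquad \mu_M(\varphi)=\ddb b_M\wedge[\varphi].$$
Let $r=\rk u$, and let $X^\circ$ be the Zariski open set where $\eta$ has rank $r$. On $X^\circ$ the map $w$ has image a subbundle $W\subset K_X^{\oplus d}$. Locally there are coordinates $(y,z)$ such that $dy_1,\dots,dy_r$ are among the $\alpha_j$, say the first $r$. By \eqref{slopes}, $b_M$ depends only on $y$. Identifying the $n$-forms $w_k$ with functions, we have, up to a positive constant,
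\begin{equation}\label{mu}
\mu_M=\sum_{k,l\leq r}\frac{\partial^2b_M}{\partial y_k\partial\bar y_l}\,w_k\bar w_l .
\end{equation}
So over $X^\circ$ the positive measure $\mu_M$ depends only on $w$.

\begin{lem}\label{key}
Let $w$ be a holomorphic section of $W$ on the preimage $\wt X^\circ$ of $X^\circ$. If $\mu_M(w)=0$ for some $M\neq0$, then $w=0$.
\end{lem}
\begin{proof}
Locally write $w=w(\varphi)$, where $\varphi$ is the contraction of a holomorphic volume form with a holomorphic vector field $v$. The $n$-form $g=\partial b_M\wedge\varphi$ depends only on $w$. By \eqref{mu} and the Cauchy--Schwarz inequality for the positive current $\ddb b_M$, we have $\db g=0$. By \eqref{slopes}, $g$ agrees at almost every point with one of the $w_j$. Since $\wt X^\circ$ is connected, we may renumber so that $g=w_1$.

Put $J=\{j:w_j\equiv w_1\}$. For $j\notin J$ the forms $w_j$ and $g$ differ almost everywhere. Hence $\partial b_M\in\{\alpha_j:j\in J\}$ almost everywhere, and by \eqref{slopes} the same holds for every $b_{\sigma(\gamma)M}$. The closed forms $\beta_j=\alpha_j-\alpha_1$, $j\in J$, define a foliation $\mathcal G$ on $X$, say of codimension $q$. The field $v$ is tangent to $\mathcal G$, so we may assume $q<n$. Along a plaque of $\mathcal G$, all the functions $b_{\sigma(\gamma)M}$ agree up to additive constants.

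For $x\in\wt X$, let $\nu_x$ be the largest ultrametric norm on $V$ such that
$$\nu_x\big(\sigma(\gamma)Me_i\big)\leq\exp b_{\sigma(\gamma)M}(x)\qquad\text{for all }\gamma\in\pi_1(X)\text{ and all }i.$$
It exists because $u(x)$ satisfies these conditions and because the vectors involved span $V$, by irreducibility. Let $u'(x)\in\cB$ be the norm proportional to $\nu_x$. The map $u'$ is equivariant. It is Lipschitz, since the functions $b_{\sigma(\gamma)M}$ have a common Lipschitz constant. Along a plaque $\nu_x$ changes only by a scalar, so $u'$ is constant on plaques.

Now $D=d(u,u')^2$ is a Lipschitz function on $X$. For a fixed $p\in\cB$, the function $d(\cdot,p)^2-|h|^2$ is convex on each apartment. So, outside $\Sigma$, the local function $D-|h|^2$ is psh along plaques. Consider the smooth closed form
$$\Theta=\Big(\sum_{j\in J}i\beta_j\wedge\bar\beta_j\Big)^q\wedge\omega^{n-q-1}.$$
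Since $\ddb|h|^2=2\eta$, we obtain
$$\ddb D\wedge\Theta\geq2\eta\wedge\Theta$$
outside $\Sigma$ and the analytic set where the $\beta_j$ drop rank. Stokes' formula, with cut-off functions along this exceptional set, gives $\int_X\eta\wedge\Theta=0$. Thus all $\alpha_j$ vanish on $\mathcal G$. In particular $\alpha_j(v)=0$ for all $j$, that is, $w=0$.
\end{proof}

Fix $T$. Below, $t\in[0,T]$, all norms on $\wh X$ are taken with the weight $e^{-t\psi}$, and the constants do not depend on $t$.

\begin{lem}\label{poincare}
There is a constant $C$ such that every smooth compactly supported $(n-1,0)$-form $\varphi$ on $\wh X$ satisfies, with $w=w(\varphi)$,
$$\|w\|^2\leq C\|\db w\|^2+C\int_{\wh X}e^{-t\psi}\mu_{\rm id}(\varphi).$$
\end{lem}
\begin{proof}
We first show that for $a,\delta>0$ there is $C$ such that
\begin{equation}\label{local}
\int_{B(x,1)}|w|^2\leq\int_{\wt X}e^{-a\,d(x,\cdot)}\Big(\delta|w|^2+C|\db w|^2+C\mu_M(\varphi)\Big)
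\end{equation}
for all $x\in\wt X$, all $M\neq0$ and all smooth $\varphi$ on $\wt X$.

Otherwise there are $x_k,M_k,\varphi_k$ violating \eqref{local} with $C=k$ and with left side equal to $1$. By equivariance we may assume that $x_k$ converges and that $b_{M_k}\to b_M$ modulo constants. The $w(\varphi_k)$ are bounded in $L^2_{\rm loc}$, and $\db w(\varphi_k)\to0$ in $L^2_{\rm loc}$. By ellipticity and Rellich's theorem, a subsequence converges in $W^{1,2}_{\rm loc}$ to a holomorphic $w\neq0$, which lies in $W$ over $X^\circ$. The gradients of $b_{M_k}$ converge weak-$*$ in $L^\infty$. After one integration by parts we may therefore pass to the limit in \eqref{mu}. This gives $\mu_M(w)=0$ on $\wt X^\circ$, contrary to Lemma~\ref{key}.

Apply \eqref{local} to the lift of $\varphi$ with $M={\rm id}$, multiply by $e^{-t\psi(x)}$, and integrate over $x\in\wh X$. The function $\psi$ is Lipschitz, and $\wt X$ has at most exponential volume growth. So for $a$ large there are $c_1,c_2>0$ such that, for all $x'$,
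$$\int_{B(x',1)}e^{-t\psi}\geq c_1e^{-t\psi(x')},\qquad\int_{\wt X}e^{-a\,d(\cdot,x')}e^{-t\psi}\leq c_2e^{-t\psi(x')}.$$
Exchange the two integrations and take $\delta=c_1/2c_2$.
\end{proof}

The form $\eta$ may be degenerate, so we only expect an estimate for $\db$ in the directions of the $\bar\alpha_j$. To isolate these we use the complete K\"ahler metrics $\omega_\epsilon=\eta+\epsilon\omega$, $0<\epsilon\leq1$, with norms $\|\cdot\|_\epsilon$. For an $(n,1)$-form $g$, the norm $\|g\|_\epsilon$ increases as $\epsilon$ decreases \cite{Dm}. We put $\|g\|_*=\sup_\epsilon\|g\|_\epsilon$.

\begin{lem}\label{solve}
There is a constant $C_0$ such that, for every $\db$-closed $(n,1)$-form $g$ on $\wh X$ with $\|g\|_*<\infty$, the equation $\db U=g$ has a solution with $\|U\|\leq C_0\|g\|_*$.
\end{lem}
\begin{proof}
Write a compactly supported smooth $(n,1)$-form as $v=\omega_\epsilon\wedge\varphi$, and put $w=w(\varphi)$. Then
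$$\|v\|_\epsilon^2=\|\varphi\|_\epsilon^2=\int\omega_\epsilon\wedge[\varphi]\,e^{-t\psi}=\|w\|^2+\epsilon\int\omega\wedge[\varphi]\,e^{-t\psi},$$
and $\|\db^*v\|=\|\partial\varphi-t\partial\psi\wedge\varphi\|$. The Bochner--Kodaira identity (see \cite{Be}) reads
$$\int t\,\ddb\psi\wedge[\varphi]\,e^{-t\psi}+\|\db\varphi\|_\epsilon^2=\|\db v\|_\epsilon^2+\|\db^*v\|^2=:Q.$$
After an integration by parts it involves only first derivatives of $\psi$, so it holds for Lipschitz $\psi$ by regularization. Hence $\|\db\varphi\|^2_\epsilon\leq Q$. Since $\eta\leq\omega_\epsilon\leq2\omega$, this gives $\|\db w\|^2\leq2Q$.

By \eqref{slopes}, $\partial b_{\rm id}$ has length at most one for $\omega_\epsilon$. Integrating by parts, we find
$$\int e^{-t\psi}\mu_{\rm id}(\varphi)\leq C\|\varphi\|_\epsilon\big(\|\db\varphi\|_\epsilon+\|\db^*v\|\big)\leq2C\|v\|_\epsilon Q^{1/2}.$$
Lemma~\ref{poincare} now gives a constant $C_1$, independent of $\epsilon$, with
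\begin{equation}\label{apriori}
\|w\|^2\leq C_1^2\,Q+\tfrac14\|v\|_\epsilon^2 .
\end{equation}
By completeness, \eqref{apriori} holds for all $v$ in the domains of both $\db$ and $\db^*$.

Up to a constant of modulus one, $\langle g,v\rangle_\epsilon=\int g\wedge\bar\varphi\,e^{-t\psi}$, which does not involve $\epsilon$. It is bounded by $\|g\|_{\epsilon'}\|\varphi\|_{\epsilon'}$ for every $\epsilon'$, and hence by $\|g\|_*\|w\|$. Applying this and \eqref{apriori} to the projection of $v$ on $\ker\db$, we get
$$|\langle g,v\rangle_\epsilon|^2\leq\|g\|_*^2\big(C_1^2\|\db^*v\|^2+\tfrac14\|v\|_\epsilon^2\big)$$
for all $v$ in the domain of $\db^*$. By the Hahn--Banach theorem,
$$g=\db U_\epsilon+g_\epsilon,\qquad\|U_\epsilon\|\leq C_1\|g\|_*,\qquad\|g_\epsilon\|_\epsilon\leq\tfrac12\|g\|_*.$$
Take weak limits as $\epsilon\to0$. By the monotonicity of the norms we obtain $g=\db U'+g'$ with $\|U'\|\leq C_1\|g\|_*$ and $\|g'\|_*\leq\frac12\|g\|_*$. The form $g'$ is closed, so we can repeat the argument and sum. The lemma follows with $C_0=2C_1$.
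\end{proof}

The last step is a change of weight in the manner of Donnelly--Fefferman \cite{DF} and Berndtsson--Charpentier \cite{BC}.

\begin{proof}[Proof of Theorem~\ref{density}]
Put $\lambda=1/(2C_0)$. It is enough to show that $\cH_{t-2\lambda}$ is dense in $\cH_t$ for all $t\in[0,T]$. If $\kappa$ is a $1$-Lipschitz function of $\psi$, then $i\partial\kappa\wedge\db\kappa\leq\eta$, so $\|\db\kappa\wedge U\|_*\leq\|U\|$ for every $(n,0)$-form $U$.

Let $s\in\cH_t$. Let $\zeta_R$ be the piecewise linear function of $\psi$ which equals $1$ for $\psi\leq R$ and $0$ for $\psi\geq R+1$, and put $g=\db\zeta_R\wedge s$. Then $\|g\|_*\to0$ as $R\to\infty$.

Let $\kappa=\min\{(\psi-R)^+,k\}$, and let $s_k$ be the solution of $\db s_k=g$ of minimal norm for the weight $e^{-t\psi+\lambda\kappa}$. Then $U=e^{\lambda\kappa}s_k$ is orthogonal to $\cH_t$ for the weight $e^{-t\psi}$. Lemma~\ref{solve} gives
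$$\|U\|\leq C_0\|\db U\|_*\leq C_0\big(e^\lambda\|g\|_*+\lambda\|U\|\big),$$
so that $\|U\|\leq2C_0e^\lambda\|g\|_*$. Letting $k\to\infty$, we get a solution $s_\infty$ of $\db s_\infty=g$ with
$$\int|s_\infty|^2e^{-t\psi+2\lambda(\psi-R)^+}\leq4C_0^2e^{2\lambda}\|g\|_*^2 .$$
Therefore $\zeta_Rs-s_\infty$ lies in $\cH_{t-2\lambda}$, and it tends to $s$ in $\cH_t$ as $R\to\infty$.
\end{proof}

\section{Extension and vanishing theorems}\label{sec:4}
\subsection{The rank of a pluriharmonic map}
To combine Theorem~\ref{density} with Lemma~\ref{OT}, we need the function \eqref{psi} to be adapted to $\sh_\sigma$. Factorization theorems of this kind go back to Katzarkov and Zuo, and are usually derived from Lefschetz theorems for holomorphic $1$-forms; see \cite{Zu} and \cite{Ey2}. We deduce the statement we need from Theorem~\ref{density}, using Poincar\'e series as in \cite{Gr} and \cite[Chapter 13]{Ko}.

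\begin{prop}\label{rank}
Let $\sigma$ be of type I and let $u$ be a pluriharmonic map. Then $\sdim\sigma=\rk u$. On every Galois covering on which $\sigma$ is trivial, the function \eqref{psi} is adapted to $\sh_\sigma$.
\end{prop}
\begin{proof}
Put $r=\rk u$. We prove $\sdim\sigma\leq r$ by induction on $n$. We may assume that $r<n$, that the $\alpha_j$ are global forms, and that $\Omega=\alpha_1\wedge\dots\wedge\alpha_r\neq0$. Let $\wh X$ be the covering with fundamental group $\Gamma_0$. Its degree is infinite because $\sigma$ is unbounded. The number of vertices of $\cB$ in a ball grows at most exponentially with the radius, so we can fix $T$ with
$$\sum_{\gamma\in\Gamma_0\backslash\pi_1(X)}e^{-Td(\sigma(\gamma)o,o)}<\infty .$$
The $(0,r)$-form $\xi=e^{-T\psi}\overline\Omega$ on $\wh X$ is then $L^2$. It is $\db$-closed, since $\db\psi$ lies almost everywhere in the span of the $\bar\alpha_j$.

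We claim that its harmonic part is not zero. Otherwise $\xi=\lim\db\xi_k$ in $L^2$, with $\xi_k$ smooth and compactly supported. Let $S$ run through the linear sections of $X$ of dimension $r$ in a projective embedding. For general $S$ the map $\pi_1(S)\to\pi_1(X)$ is onto, so the preimage $\wh S$ is connected and $\sigma|_S$ is of type I. By Fubini's theorem, after passing to a subsequence, $\db\xi_k\to\xi$ in $L^2(\wh S)$ for almost every $S$. Choose such an $S$ for which $u|_S$ is pluriharmonic and $\Omega|_S\neq0$. By Stokes' formula,
$$\int_{\wh S}\tau\wedge\overline\Omega\,e^{-T\psi}=0\qquad\text{for all }\tau\in H^r_{(2)}(\wh S).$$
Thus the non-zero element $\Omega|_{\wh S}$ of $\cH_T$ is orthogonal to $\cH_0$. This contradicts Theorem~\ref{density} for $S$.

The conjugate of the harmonic part is a non-zero $s\in H^r_{(2)}(\wh X)$. By Lemma~\ref{gromov}(i), $\alpha_j\wedge s=0$ for all $j$. So $s=g\Omega$ with $g$ meromorphic, and $dg\wedge\Omega=0$ because $s$ is closed. The function $g$ is not constant, as $\Omega$ is not $L^2$ on $\wh X$.

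For $k\geq2$, the sum of $s^{\otimes k}$ over the fibres of $\wh X\to X$ converges locally uniformly. It equals $p_k\Omega^{\otimes k}$, where $p_k(x)=\sum_{\hat x\mapsto x}g(\hat x)^k$ is a rational function on $X$ with $dp_k\wedge\Omega=0$. These power sums determine the non-zero values of $g$ over a general $x$. If they were all constant, $g$ would take only countably many values. So some $p_k$ is not constant.

Let $Z$ be a component of a general fibre of this $p_k$. The $\alpha_j$ have rank $r-1$ on $Z$. By Lemma~\ref{normal} and the induction hypothesis, $\sdim(\sigma|_Z)\leq r-1$ for almost every $Z$. Hence through almost every point of $X$ passes a subvariety of codimension at most $r$ on which $\sigma$ has finite image. This proves $\sdim\sigma\leq r$.

Conversely, $\sigma$ is trivial on a general fibre $F$ of $\sh_\sigma$ by Lemma~\ref{normal}. The psh functions $d(u,p)^2$, $p\in\cB$, descend to the compact manifold $F$, so $u$ is constant along $F$. Thus $r\leq\sdim\sigma$. Moreover, over a small general ball of the base, $\psi$ is a pull-back, and it is strictly psh there because $\eta$ has rank $\sdim\sigma$.
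\end{proof}

\subsection{Extension of canonical forms}
\begin{thm}\label{ext}
Let $\sigma$ be of type I or II, and let $\wt X$ be a Galois covering on which $\sigma$ is trivial. Suppose that, for almost every fibre $F$ of $\sh_\sigma$, the manifold $\wt F$ carries a non-zero $L^2$ holomorphic form of top degree. Then $H^n_{(2)}(\wt X)\neq0$.
\end{thm}
\begin{proof}
For type II, apply Lemma~\ref{OT} to the negative function of Lemma~\ref{vhs}. In this case $\cH_T\subset\cH_0$. For type I, Proposition~\ref{rank} and Lemma~\ref{OT} give $\cH_T\neq0$, and Theorem~\ref{density} gives $\cH_0\neq0$.
\end{proof}

\subsection{Vanishing on the fibres}
From now on $\wt X$ is the universal cover. For a fibration $f:X\to Y$, let $N$ be the image of $\pi_1(F)$ in $\pi_1(X)$. Then $\wt F\to F$ is Galois with group $N$. It is in general not the universal cover of $F$.

\begin{lem}\label{hodge}
Over the open set $Y^\circ$ where $f$ is smooth, the subspaces $H^1(N,\Q)\subset H^1(F,\Q)$ form a subvariation of Hodge structure of $R^1f_*\Q$.
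\end{lem}
\begin{proof}
Let $P$ be the kernel of $\pi_1(Y^\circ)\to\pi_1(X)/N$, and let $\mathbb V\subset R^1f_*\Q$ be the local system of $P$-invariants. Inner automorphisms act trivially on $H^1(N,\Q)$, so $H^1(N,\Q)\subset\mathbb V_y$. The local system $R^1f_*\Q$ is semisimple and $P$ is normal. Hence $\mathbb V$ is a sum of isotypic components, and therefore a subvariation \cite[Section 4.2]{De}.

The monodromy of $f^*\mathbb V^\vee$ factors through $\pi_1(X)$, so this variation extends to a polarized variation $\mathbb W$ on $X$. By the decomposition theorem \cite{Sa}, the map
$$H^1(X,\mathbb W)\longrightarrow H^0(Y^\circ,R^1f_*\Q\otimes\mathbb V^\vee)$$
is onto. Lift the tautological section to a cocycle on $\pi_1(X)$. Since $N$ acts trivially on $\mathbb W$, the cocycle restricts to a homomorphism $N\to\mathbb V_y^\vee$, which induces the natural map $\pi_1(F)\to\mathbb V_y^\vee$. Hence $\mathbb V_y\subset H^1(N,\Q)$.
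\end{proof}

\begin{thm}\label{vanishing}
Suppose that $\pi_1(X)$ has a generically large linear representation $\rho$ over some field. For every fibration $f$ of $X$ and almost every fibre $F$, we have $H^p_{(2)}(\wt F)=0$ for $p<\dim F$. Consequently
$$\chi(F,K_F)=\dim_NH^{\dim F}_{(2)}(\wt F).$$
\end{thm}
For $F=X$ and complex $\rho$ this is \cite[Theorem A]{DW}.
\begin{proof}
We use induction on $\dim F$, and assume $\dim F>0$. Then $\rho(N)$ is infinite. We may replace $X$ by a finite \'etale cover, as this does not change $\wt F$. By Lemma~\ref{gromov}(ii) and the induction hypothesis, it suffices to find a fibration $f'$ of $X$ which refines $f$ and has smaller fibres, such that for very general $F$ the manifold $\wt F$ carries a Lipschitz psh function adapted to $f'|_F$.

Suppose that $\rho(N)$ is not virtually solvable. Take $\sigma$ from Lemma~\ref{supply}, and let $f'$ be the Stein factorization of $(f,\sh_\sigma)$. For very general $F$, the fibration $f'|_F$ is the Shafarevich fibration of $\sigma|_F$. It is not constant, because $\sigma(N)$ is infinite. The representation $\sigma|_F$ has the same type as $\sigma$, by Lemma~\ref{normal} in the case of type I. So Proposition~\ref{rank} or Lemma~\ref{vhs} provides the function.

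Suppose that $\rho(N)$ is virtually solvable. Let $H\subset G$ be the Zariski closures of $\rho(N)$ and $\rho(\pi_1(X))$. The image of $\pi_1(X)$ in the linear algebraic group $G/H^0$ is residually finite. After a finite \'etale cover we may therefore assume that $H$ is connected. It is then solvable of positive dimension, so its abelianization is infinite and $H^1(N,\Q)\neq0$. The subvariation of Lemma~\ref{hodge} defines a non-zero quotient of the relative Albanese variety of $f$. Let $f'$ be the Stein factorization of the corresponding relative Albanese map. A basis of the holomorphic $1$-forms in $H^1(N,\C)$ has primitives $z_1,\dots,z_k$ on $\wt F$, and $(1+\sum|z_j|^2)^{1/2}$ is the required function.

The last assertion follows from \eqref{atiyah}.
\end{proof}

\section{Positivity theorem}\label{sec:5}
\subsection{The statement}
We now allow $X$ to have canonical Gorenstein singularities. Let $\mu:X'\to X$ be a resolution. Then $R\mu_*K_{X'}=K_X$, and the Albanese map of $X'$ factors through $X$. Moreover $\pi_1(X')=\pi_1(X)$ by \cite{Ta}. The following statement contains Theorem~\ref{thb}.

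\begin{thm}\label{main}
Let $X$ be a projective variety of general type with canonical Gorenstein singularities, and suppose that $\pi_1(X)$ has a large linear representation $\rho$ over some field. Then $\chi(X,K_X)>0$, and the universal cover of $X'$ carries a non-zero $L^2$ holomorphic $n$-form.
\end{thm}

The two conclusions are equivalent by Theorem~\ref{vanishing}.

\subsection{The case of a finite Albanese map}
This is the only place where the Gorenstein condition is used. The use of the derivative complex follows \cite{EL}.

\begin{prop}\label{abelian}
Let $X$ be a projective variety of general type with canonical Gorenstein singularities, and let $a:X\to A$ be a finite morphism to an abelian variety. Then $\chi(X,K_X)>0$.
\end{prop}
\begin{proof}
Take for $\mu$ the functorial resolution. We omit pull-backs of line bundles and forms from the notation. Suppose that $\chi(X,K_X)\leq0$. By generic vanishing \cite{GL1}, $H^0(X',K_{X'}\otimes P)=0$ for general $P\in\Pic^0(A)$.

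Now let $P\in\Pic^0(A)$ be arbitrary. By Serre duality, $H^n(X',P^{-1})$ becomes zero when $P$ is moved in a general direction $\bar\beta\in H^1(A,\mathcal O_A)$. By \cite[Corollary 3.3]{GL2}, the cohomology at nearby points in that direction is the cohomology of cup product with $\bar\beta$. So $\bar\beta\wedge:H^{n-1}(X',P^{-1})\to H^n(X',P^{-1})$ is onto. Conjugating harmonic forms, we see that
\begin{equation}\label{onto}
\beta\wedge:\ H^0(X',\Omega^{n-1}_{X'}\otimes P)\longrightarrow H^0(X',K_{X'}\otimes P)
\end{equation}
is onto for $\beta$ in a dense Zariski open subset of $H^0(A,\Omega_A^1)$.

By \cite{CJ}, $a_*K_X$ is a direct sum of sheaves $p_i^*\mathcal F_i\otimes Q_i$, where $p_i$ is a quotient map of abelian varieties, $\mathcal F_i$ is M-regular and $Q_i$ is a torsion line bundle. M-regular sheaves are continuously globally generated \cite{PP}. Hence the evaluation map
$$\bigoplus_{P\in\Pic^0(A)}H^0(A,a_*K_X\otimes P)\otimes P^{-1}\longrightarrow a_*K_X$$
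is onto. Since $a$ is finite, so is $a^*a_*K_X\to K_X$. As $K_X$ is a line bundle, we can cover $X$ by finitely many Zariski open sets $U_i$ such that some $s_i\in H^0(X,K_X\otimes P_i)$ has no zero on $U_i$.

Choose $\beta$ such that \eqref{onto} is onto for all $P_i$, and write $s_i=\beta\wedge\varphi_i$. On the smooth locus of $U_i$, the quotient $v_i=\varphi_i/s_i$ is a regular vector field with $\beta(v_i)=1$. It lifts to a vector field on $\mu^{-1}(U_i)$, because $\mu$ is functorial \cite[Corollary 4.7]{GKK}. So $\beta$ has no zero on $X'$. But every holomorphic $1$-form on a smooth projective variety of general type has a zero \cite{PS}.
\end{proof}

\subsection{Proof of the statement}
The inductive step is the following lemma.

\begin{lem}\label{step}
Let $X$ be a smooth projective variety with a generically large linear representation. Let $\sigma$ be a representation of $\pi_1(X)$ of type I or II. If the general fibre $F$ of $\sh_\sigma$ has $\chi(F,K_F)>0$, then $\chi(X,K_X)>0$.
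\end{lem}
\begin{proof}
By Theorem~\ref{vanishing}, $\wt F$ carries a non-zero $L^2$ holomorphic form of top degree for almost every $F$. By Theorem~\ref{ext}, so does $\wt X$. Now apply Theorem~\ref{vanishing} to the constant fibration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $n$, the case of a point being clear. We may replace $X$ by a finite \'etale cover.

Suppose first that some subgroup of finite index in $\pi_1(X)$ has a linear representation whose image is not virtually solvable. By Lemma~\ref{supply} we may assume that $\pi_1(X)$ has a representation $\sigma$ of type I or II. The general fibre $F\subset X$ of $\sh_\sigma$ has dimension less than $n$. It is a general fibre of a proper morphism defined on an open subset of $X$, so it has canonical Gorenstein singularities and is of general type. The restriction of $\rho$ to $F$ is large. By induction $\chi(F,K_F)>0$, and Lemma~\ref{step} applied to $X'$ concludes.

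In the remaining case we may assume that $\rho$ has solvable image. No finite \'etale cover of $X'$ fibres over a hyperbolic orbifold curve, because cocompact Fuchsian groups are linear and not virtually solvable. Delzant \cite{Dz} proved that every solvable quotient of $\pi_1(X')$ is then virtually nilpotent. So we may assume that the image of $\rho$ is nilpotent.

Let $Z\subset X$ be a subvariety contracted by the Albanese map, and let $Z'\to X'$ be a morphism from a smooth projective variety whose image in $X$ is $Z$. The map $H_1(Z',\Q)\to H_1(X',\Q)$ is zero. By the strictness of morphisms of mixed Hodge structures, the induced map of Malcev completions of fundamental groups is trivial; see \cite{Ka}. So $\pi_1(Z')$ has finite image under $\rho$. Since $\rho$ is large, $Z$ is a point. The Albanese map of $X$ is therefore finite, and Proposition~\ref{abelian} applies.
\end{proof}

\subsection{Byproduct: representations with semisimple Zariski closure}
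If the solvable case never occurs in the induction, generic largeness is enough.

\begin{thm}\label{semisimple}
Let $X$ be a smooth projective variety with a generically large linear representation $\rho$ over some field. Suppose that the identity component of the Zariski closure of $\rho$ is semisimple. Then $\chi(X,K_X)>0$.
\end{thm}
\begin{proof}
If $n>0$, the image of $\rho$ is infinite, hence not virtually solvable. On a finite \'etale cover, Lemma~\ref{supply} gives a representation $\sigma$ of type I or II. Let $F$ be a very general fibre of $\sh_\sigma$. Then $\rho|_F$ is generically large. Its Zariski closure is normal in that of $\rho$, so its identity component is semisimple. We conclude by induction on $n$ and Lemma~\ref{step}.
\end{proof}

\section{Application: Geometric genus of \'etale covers}\label{sec:6}
The Euler characteristic is an alternating sum, so its positivity does not by itself produce a canonical form. On suitable \'etale covers it does. We write $p_g=h^0(K)$.

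\begin{thm}\label{genus}
Let $X$ be a smooth projective variety of general type whose fundamental group is large and linear over some field. Let $X_k\to X$ be the finite \'etale covers, of degrees $d_k$, given by a decreasing sequence of normal subgroups of finite index with trivial intersection. Then
$$\lim_{k\to\infty}\frac{p_g(X_k)}{d_k}=\chi(X,K_X)\geq1 .$$
\end{thm}
Such sequences exist, since finitely generated linear groups are residually finite. The largeness assumption holds whenever $X$ is aspherical or has Stein universal cover.
\begin{proof}
We use Kazhdan's normal family argument. Fix $p<n$, and let $m_k$ be the largest pointwise norm of a holomorphic $p$-form of $L^2$ norm one on $X_k$. If $m_k$ did not tend to zero, we could move the extremal points into a fixed fundamental domain and lift the extremal forms to $\wt X$. The injectivity radii of the maps $\wt X\to X_k$ tend to infinity, so a subsequence would converge to a non-zero element of $H^p_{(2)}(\wt X)$. This contradicts Theorem~\ref{vanishing}.

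Summing the squared pointwise norms of an orthonormal basis and integrating gives
$$h^{p,0}(X_k)\leq\binom np\,m_k^2\,d_k\,{\rm vol}(X)=o(d_k).$$
Hence $p_g(X_k)=\chi(X_k,K_{X_k})+o(d_k)=d_k\,\chi(X,K_X)+o(d_k)$, and Theorem~\ref{main} finishes the proof.
\end{proof}

\end{document}
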